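\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The range of the distributional Jacobian]{The range of the distributional Jacobian in fractional Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jacobian determinant of a map in $\dot W^{s,q}(\R^n;\R^n)$ is the divergence of a vector field in $\dot W^{ns-n+1,q/n}$. We show that every such divergence is the Jacobian of a single map if $s<\max\{\frac n{n+1},\frac nq\}$. For $q=n$ this covers all orders $\frac{n-1}n\le s<1$, and there is a continuous right inverse. Thus the surjectivity asked for by Coifman, Lions, Meyer and Semmes, recently disproved for $s=1$, holds at every lower order at which the Jacobian is defined. Apart from one H\"older endpoint, the same inequality is necessary and sufficient for the solvability of the Dirichlet problem with arbitrary compatible data. As an application, the exponent $\frac n{n+1}$ in the chain rule of Gladbach and Olbermann and in the continuity theorem of Li and Schikorra is optimal in every dimension.
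\end{abstract}

\maketitle

\section{Introduction}

The equation $\det\nabla u=f$ arises in nonlinear elasticity, in mass transport and in the theory of compensated compactness. For positive H\"older continuous data it was solved by Dacorogna and Moser \cite{DM}. Rivi\`ere and Ye \cite{RY} and McMullen \cite{Mc} found H\"older continuous solutions for data that are bounded and bounded away from zero, and Cupini, Dacorogna and Kneuss \cite{CDK} treated sign-changing data of class $C^1$. For rough data without a sign, much less is known; the lack of a systematic construction is pointed out in \cite[Section 1.2]{GKL}. The solutions in $W^{1,q}$, $q<n$, obtained in \cite{KRW} satisfy the equation pointwise, which does not determine the distributional Jacobian. Particular singular measures were realized as distributional Jacobians in \cite{Mu,HLM}.

Coifman, Lions, Meyer and Semmes \cite{CLMS} proved that the Jacobian maps $\dot W^{1,n}$ into the Hardy space $\mathcal H^1$, and asked whether it is onto. Iwaniec \cite{Iw} conjectured that it has a continuous right inverse from $\mathcal H^p$ to $\dot W^{1,np}$. Every element of $\mathcal H^p$ is an infinite sum of Jacobians \cite{CLMS,Hy}. However, a very recent preprint \cite{neg} shows that a single Jacobian does not suffice; see \cite{Li} for inhomogeneous spaces.

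The Jacobian also makes sense for maps with less than one derivative \cite{SY,BN}. By a theorem of Brezis and Nguyen \cite{BN}, the largest fractional Sobolev space to which it extends is $W^{\frac{n-1}n,n}$. To our knowledge, its range has not been determined on any fractional space. A related question is whether it keeps its geometric meaning there. Gladbach and Olbermann \cite{GO} proved the chain rule in $W^{s,q}$ for $s\ge\frac n{n+1}$ and $sq\ge n$. Li and Schikorra \cite{LS} showed that maps in $W^{s,n/s}$ with positive Jacobian are continuous, again for $s\ge\frac n{n+1}$. These results leave open the orders between $\frac{n-1}n$ and $\frac n{n+1}$. The closest earlier construction in this range is due to Wenger and Young \cite{WY}. Their maps into the Heisenberg group project to planar $C^{0,s}$ maps, $s<\frac23$, with prescribed boundary values and with Jacobian zero.

In this paper we determine the range of the Jacobian on $\dot W^{s,n}$ for all admissible $s<1$, and on $\dot W^{s,q}$ whenever $s<\frac n{n+1}$ or $sq<n$ (Theorem~\ref{thm:range}). We also show that this region of exponents is sharp for the Dirichlet problem and for the chain rule (Theorem~\ref{thm:dir}).

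Our starting point is an idea from the work of Kr\"omer and Kru\v z\'\i k \cite{KK} on concentrations of gradients at the boundary. They split a sequence into a boundary part and an interior part with disjoint supports, so that nonlinear expressions add up. They then generate the boundary part from rescaled point concentrations on half balls, one for each cube of a grid. The determinant is their example of a quasiconvex integrand which detects such concentrations. We use this effect as a tool: a concentration on the common face of two cubes moves any prescribed amount of Jacobian from one cube to the other. Separating the boundary of a cube from its interior then lets us pass to a finer grid, at a cost small enough to be summed over all scales.

Several other ingredients have precedents. Masses are matched on successively finer grids in \cite{RY,Mc}, and \cite{WY} also iterates a filling step with a large fixed ratio of scales. Homogeneous extension from the boundary of a cube is standard in the theory of Sobolev maps \cite{Be}. The tubes in Lemma~\ref{lem:tube} are related to the dipoles of \cite{BCL} and to the Mikado flows of \cite{DS}.

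\section{Notation and preliminaries}

Cubes are closed and parallel to the axes, and $\|\cdot\|_p$ is the norm of $L^p(\R^n)$. With $\Delta_hu:=u(\cdot+h)-u$, $0<\alpha<1$ and $1\le p\le\infty$, let
\[
[u]_{\alpha,p}:=\Big(\int_{\R^n}\frac{\|\Delta_hu\|_p^p}{|h|^{\alpha p}}\,\frac{dh}{|h|^n}\Big)^{1/p}.
\]
Here and below, the usual modification is understood if an exponent is infinite. The space $\dot W^{\alpha,p}$ consists of the locally integrable maps on $\R^n$ with finite seminorm. It is a Banach space modulo constants, and $W^{\alpha,p}:=L^p\cap\dot W^{\alpha,p}$. For $p=\infty$ these are H\"older spaces. We also put $\dot W^{0,1}=W^{0,1}:=L^1$ and $[\cdot]_{0,1}:=\|\cdot\|_1$.

For locally Lipschitz $u,w:\R^n\to\R^n$ we have the Piola identity
\begin{equation}\label{piola}
\dv\big((\cof\nabla u)^Tw\big)=\cof\nabla u\cdot\nabla w .
\end{equation}
Lipschitz maps $u_k$ on a cube \emph{converge boundedly} to $u$ if they converge uniformly and their gradients are equibounded. In this case, $\det\nabla u_k$ converges to $\det\nabla u$ weakly$^*$ in $L^\infty$.

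\subsection{Global assumptions}
Throughout, we assume that
\begin{equation}\label{H}\tag{H}
n\ge2,\quad\text{and either}\quad \tfrac{n-1}n<s<1,\ n\le q\le\infty,\quad\text{or}\quad s=\tfrac{n-1}n,\ q=n.
\end{equation}
We abbreviate
\[
\tau:=ns-n+1\in[0,1),\qquad r:=\frac qn\in[1,\infty],\qquad\beta:=\frac1{n+1}.
\]
Note that $\tau=0$ only occurs together with $r=1$. The space of data is
\[
\dot W^{\tau-1,r}:=\{\dv G\mid G\in\dot W^{\tau,r}(\R^n;\R^n)\},\qquad
\|f\|_{\tau-1,r}:=\inf_{\dv G=f}[G]_{\tau,r}.
\]
Being a quotient by a closed subspace, it is a Banach space. For $\tau>0$ it is the homogeneous Besov space $\dot B^{\tau-1}_{r,r}$.

\subsection{The distributional Jacobian}
We recall the Jacobian of \cite{SY,BN}, along with the estimates needed later. Fix $\eta\in C_c^\infty(B_1)$ with $\int\eta=1$. For $u\in\dot W^{s,q}(\R^n;\R^n)$ and $t>0$ let
\[
u_t:=t^{-n}\eta(\cdot/t)*u,\qquad
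\omega_u(t):=t^{-s-n}\int_{|h|<t}\|\Delta_hu\|_q\,dh .
\]
By H\"older's inequality and Fubini's theorem,
\begin{equation}\label{omega}
\sup_t\omega_u(t)+\|\omega_u\|_{L^q(dt/t)}\le C[u]_{s,q},\qquad
\lim_{t\to0}\omega_u(t)=0\ \text{ if }q<\infty .
\end{equation}
The derivatives of $(x,t)\mapsto u_t(x)$ of order $k\in\{1,2\}$ are convolutions of $u$ with kernels of mean zero. Their $L^q$ norms in $x$ are therefore at most $Ct^{s-k}\omega_u(t)$. For $Y_t:=(\cof\nabla u_t)^T\partial_tu_t$, this and \eqref{piola} give
\begin{equation}\label{Y}
\partial_t\det\nabla u_t=\dv Y_t,\qquad
\|Y_t\|_r+t\|\nabla Y_t\|_r\le Ct^{\tau-1}\omega_u(t)^n .
\end{equation}
The last bound is integrable near $t=0$. Hence, in the sense of distributions,
\begin{equation}\label{Det}
\Det\nabla u:=\lim_{\sigma\to0}\det\nabla u_\sigma=\det\nabla u_t-\dv\int_0^tY_\sigma\,d\sigma .
\end{equation}
The definition is local, so it extends to $W^{s,q}_{\rm loc}$. For locally Lipschitz $u$ it gives $\det\nabla u$.

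\begin{lem}\label{lem:cont}
Let $u_k,u\in\dot W^{s,q}$ and $u_k\to u$ in $L^1_{\rm loc}$. Suppose that $[u_k-u]_{s,q}\to0$, or that $\tau>0$ and $\sup_k[u_k]_{s,q}<\infty$. Then $\Det\nabla u_k\to\Det\nabla u$ as distributions.
\end{lem}

\begin{proof}
For fixed $t$, the first term on the right of \eqref{Det} converges locally uniformly. The second one is controlled by $\int_0^t\sigma^{\tau-1}\omega_{u_k}(\sigma)^n\,d\sigma$. By \eqref{omega} and the inequality $\omega_{u_k}\le\omega_u+\omega_{u_k-u}$, the upper limit of this integral as $k\to\infty$ tends to zero with $t$.
\end{proof}

\section{Results}

Our results depend on the condition
\begin{equation}\label{F}\tag{F}
s<\max\Big\{\frac n{n+1},\frac nq\Big\},
\end{equation}
which always holds if $q=n$. The main theorem identifies the range of the Jacobian:

\begin{thm}\label{thm:range}
Assume \eqref{H} and \eqref{F}. A distribution $f$ equals $\Det\nabla u$ for some $u\in\dot W^{s,q}(\R^n;\R^n)$ if and only if $f\in\dot W^{\tau-1,r}$. In this case, $u$ can be chosen such that
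\[
[u]_{s,q}^n\le C(n,s,q)\,\|f\|_{\tau-1,r}.
\]
If $q<\infty$ and $\tau r\ne n$, in particular if $q=n$, the choice $f\mapsto u$ can be made continuous from $\dot W^{\tau-1,r}$ to $\dot W^{s,q}$.
\end{thm}

If boundary values are prescribed, then \eqref{F} is also necessary:

\begin{thm}\label{thm:dir}
Assume \eqref{H} and $(s,q)\ne(\frac n{n+1},\infty)$, and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. The following are equivalent:
\begin{enumerate}
\item[(i)] Condition \eqref{F} holds.
\item[(ii)] For every Lipschitz map $g:\R^n\to\R^n$ and every $G\in W^{\tau,r}(\R^n;\R^n)$ vanishing outside $\Omega$, there exists $u\in g+W^{s,q}$ such that
\[
\Det\nabla u=\det\nabla g+\dv G\ \text{ in }\R^n,\qquad u=g\ \text{ outside }\Omega .
\]
\item[(iii)] The chain rule fails in $W^{s,q}$: there are a compactly supported $u\in W^{s,q}$ with $f:=\Det\nabla u\in C_c^\infty(\R^n)$, and a smooth $\Psi:\R^n\to\R^n$ with bounded first and second derivatives, such that
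\[
\Det\nabla(\Psi\circ u)\ne\det\nabla\Psi(u)\,f .
\]
\end{enumerate}
If they hold, then $\|u-g\|_q$ can be made arbitrarily small in {\rm(ii)}.
\end{thm}

Both theorems are proved in Sections~\ref{sec:nec} and~\ref{sec:suff}. They have the following consequences, proved in Section~\ref{sec:cor}. Recall that $\mathcal H^p=L^p$ for $p>1$.

\begin{cor}\label{cor}
Let $\frac{n-1}n<s<\frac n{n+1}$.
\begin{enumerate}
\item[(i)] Let $p\ge1$ and $q<\infty$ satisfy $s-\frac nq=1-\frac1p$, so that $\dot W^{s,q}$ scales like $\dot W^{1,np}$. Then every $f\in\mathcal H^p(\R^n)$ equals $\Det\nabla u$ for a map with $[u]_{s,q}^n\le C\|f\|_{\mathcal H^p}$. If $p\neq n$, then $u$ can be chosen to depend continuously on $f$.
\item[(ii)] There is $u\in W^{s,n/s}_{\rm loc}(\R^n;\R^n)$ with $\Det\nabla u=1$ which is not essentially bounded near the origin.
\end{enumerate}
\end{cor}

\begin{remark}\
\begin{itemize}
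\item[(i)] On the space $\dot W^{\frac{n-1}n,n}$ of Brezis and Nguyen, Theorem~\ref{thm:range} says that the Jacobians are exactly the divergences of integrable vector fields. At the other end of the scale $q=n$, surjectivity onto $\mathcal H^1$ fails for $s=1$ by \cite{neg}.
\item[(ii)] Exponents as in Corollary~\ref{cor}~(i) exist for every $1\le p<n+1$. Corollary~\ref{cor}~(ii) shows that the bound $s\ge\frac n{n+1}$ in \cite{LS} cannot be lowered.
\item[(iii)] The implication (iii)$\Rightarrow$(i) in Theorem~\ref{thm:dir} is essentially the chain rule of \cite{GO}. Statement (iii) also follows from maps homogeneous of degree zero if $sq<n$, and from \cite{WY} if $n=2$ and $s<\frac23$.
\item[(iv)] Two questions are not decided here. One is the excluded endpoint $C^{0,n/(n+1)}$. The other is surjectivity \emph{without} boundary conditions when \eqref{F} fails.
\end{itemize}
\end{remark}

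\section{Auxiliary results for concentrations on faces}

Let $K\ge3$ be a power of $3$, to be chosen later. A cube $Q$ splits into $K^n$ congruent cubes, its \emph{children}. In this section and the next, $C$ depends only on $n$, while $C_K$ may also depend on $K$. We measure a Lipschitz map $u:Q\to\R^n$ by
\[
\cN(u,Q):=\|\nabla u\|_{L^\infty(Q)}+\big(K^\beta\|\det\nabla u\|_{L^\infty(Q)}\big)^{1/n}.
\]
This quantity is positively $1$-homogeneous in $u$ and invariant under the rescaling $u\mapsto\rho^{-1}u(x_0+\rho\,\cdot)$. A construction is called \emph{continuous} if boundedly convergent input maps and convergent numerical parameters give boundedly convergent output on each cube.

For a ball $B=B_R(z)$, let $\kappa_B$ be the identity outside $B$, and
\[
\kappa_B(x):=z+(2|x-z|-R)^+\frac{x-z}{|x-z|}\qquad\text{for }x\in B.
\]
This $2$-Lipschitz map equals $z$ on $\frac12B:=B_{R/2}(z)$. It is an orientation preserving diffeomorphism of the remaining open annulus onto $B\setminus\{z\}$, and it preserves rays from $z$.

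The next lemma is our counterpart of the boundary point concentrations of \cite{KK}.

\begin{lem}\label{lem:transfer}
Let $\mathcal P$ be a family of cubes from a grid of side length $\rho$, and let $u$ be continuous on their union and Lipschitz on each of them. For every \emph{inner} face $F$, that is, a face shared by two cubes of $\mathcal P$, let $t_F\in\R$ be given, and let $B_F$ be the ball of radius $\rho/4$ about the center $x_F$ of $F$. Then $u$ can be changed inside the balls $B_F$ into a continuous map $\tilde u$, Lipschitz on each $P\in\mathcal P$, with
\begin{align}
\int_P\det\nabla\tilde u\,dx&=\int_P\det\nabla u\,dx+\sum_{F\subset\partial P}\pm t_F,\label{tr1}\\
\cN(\tilde u,P)&\le C_0\,\cN(u,P)+C_0\Big(K^\beta\rho^{-n}\max_{F\subset\partial P}|t_F|\Big)^{1/n}.\label{tr2}
\end{align}
Here $C_0=C_0(n)$, and the sign is $+$ if the outer normal of $P$ on $F$ is one of $e_1,\dots,e_n$. The construction is continuous.
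\end{lem}

\begin{proof}
Take $\xi\in C_c^\infty(B_{1/8})$ with $\xi=1$ on $B_{1/16}$, and a radial $\zeta\in C_c^\infty(B_{1/16})$ with integral $1$ over the coordinate hyperplanes. Let $b_i:\R^n\to\R^n$ have the $i$-th component $\zeta$ and the $k$-th component $x_k\xi$ for $k\ne i$. Then $\det\nabla b_i=\partial_i\zeta$, whence
\[
\int_{\{x_i<0\}}\det\nabla b_i\,dx=1=-\int_{\{x_i>0\}}\det\nabla b_i\,dx .
\]
The matrix $T(t):=|t|^{1/n}\operatorname{diag}(\operatorname{sgn}t,1,\dots,1)$ is continuous in $t$ and has determinant $t$. The balls $B_F$ are pairwise disjoint, and each lies in the two cubes adjacent to $F$. If $F$ is orthogonal to $e_i$, we put
\[
\tilde u(x):=u(\kappa_{B_F}(x))+T(t_F)\,b_i\Big(\frac{x-x_F}\rho\Big)\qquad\text{for }x\in B_F .
\]
The first summand is constant on $\frac12B_F$, which contains the support of the second. The two Jacobians therefore add up. By a change of variables, composition with $\kappa_{B_F}$ preserves the integral of the Jacobian over each half of $B_F$. This gives \eqref{tr1}. The bound \eqref{tr2} and the continuity follow directly from the formula.
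\end{proof}

We write $\rho_j:=K^{-j}$ for $j\in\Z$. Corrections on different scales are summed by the following standard estimate.

\begin{lem}\label{lem:sum}
Let $0<\alpha<1$, $1\le p\le\infty$, and $\rho_j^{-1}\|v_j\|_p+\|\nabla v_j\|_p\le c_j$ for $j\in\Z$. If $v=\sum_jv_j$ converges in $L^1_{\rm loc}$, then
\[
[v]_{\alpha,p}\le C(n,K,\alpha)\,\big\|(\rho_j^{1-\alpha}c_j)_j\big\|_{\ell^p}.
\]
\end{lem}

\begin{proof}
For $\rho_{k+1}<|h|\le\rho_k$ we have $\|\Delta_hv_j\|_p\le2c_j\min\{\rho_j,\rho_k\}$. Thus
\[
\rho_k^{-\alpha}\|\Delta_hv\|_p\le2\sum_jK^{-\min\{\alpha,1-\alpha\}|j-k|}\rho_j^{1-\alpha}c_j ,
\]
and Young's inequality for sequences applies.
\end{proof}

\section{Separating the boundary of a cube from its interior}

We now prescribe the integral of the Jacobian on each child of a cube, keeping the boundary values fixed. The constant in front of the new data may depend on $K$ in any way. What matters is the factor by which the size of the old map grows.

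\begin{prop}\label{prop:refine}
Let $\gamma:=\min\{\beta,1-\frac nq\}$. There are numbers $a_P\ge0$, depending only on $n,q,K$ and on the position of a child $P$ within its parent, with
\begin{equation}\label{A}
A:=\Big(K^{-n}\sum_Pa_P^q\Big)^{1/q}\le CK^\gamma\log K
\end{equation}
and with the following property. Let $u$ be Lipschitz on a cube $Q$, let $\Lambda\ge\cN(u,Q)$, and let real numbers $m_P$ satisfy $\sum_Pm_P=\int_Q\det\nabla u\,dx$. Put $\mu:=|Q|^{-1}\max_P|m_P|$. Then there is a Lipschitz map $\hat u$ with $\hat u=u$ on $\partial Q$ such that for every child $P$,
\[
\int_P\det\nabla\hat u\,dx=m_P,\qquad\cN(\hat u,P)\le a_P\Lambda+C_K\mu^{1/n}.
\]
The construction is continuous in $u$, $\Lambda$ and $(m_P)$.
\end{prop}

The proof closes this section. It uses two constructions, one for each term in the definition of $\gamma$. In both of them $Q=[-\frac12,\frac12]^n$, $\Lambda\ge\cN(u,Q)$, and $m:=\int_Q\det\nabla u\,dx$. For $\lambda\ge1$ define
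\[
\pi_\lambda:Q\to Q,\qquad\pi_\lambda(x):=\frac x{\max\{\lambda^{-1},2|x|_\infty\}} .
\]
This map is the identity on $\partial Q$, dilates $\lambda^{-1}Q$ onto $Q$, and sends the rest of $Q$ into $\partial Q$. Since $u(\partial Q)$ is a null set, the area formula shows that $\det\nabla(u\circ\pi_\lambda)=0$ a.e.\ outside $\lambda^{-1}Q$. So the outer layer carries the boundary values, and the small cube carries all of the Jacobian.

\begin{lem}\label{lem:cone}
The map $u^*:=u\circ\pi_K$ satisfies $|\int_P\det\nabla u^*\,dx|\le|m|$ and $\cN(u^*,P)\le a_P^*\Lambda$ for every child $P$, with numbers $a_P^*$ independent of $u$ such that
\[
\Big(K^{-n}\sum_P(a_P^*)^q\Big)^{1/q}\le CK^{1-n/q}\log K .
\]
\end{lem}

\begin{proof}
As $K$ is odd, $K^{-1}Q$ is a child. On it, the Jacobian has integral $m$ and $\cN\le K\Lambda$. On a child in the $k$-th layer around it, the Jacobian vanishes and $|\nabla u^*|\le CK\Lambda/k$. So we may take $a_P^*:=CK/(1+k)$, where $0\le k<K$. The $k$-th layer has at most $C(1+k)^{n-1}$ children, and $\sum_{k<K}(1+k)^{n-1-q}\le C\log K$ because $q\ge n$.
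\end{proof}

\begin{lem}\label{lem:tube}
There is a Lipschitz map $u^*$ with $u^*=u$ on $\partial Q$ such that for every child $P$,
\[
\Big|\int_P\det\nabla u^*\,dx\Big|\le C|m|,\qquad\cN(u^*,P)\le CK^\beta\Lambda .
\]
The construction is continuous in $u$ and $\Lambda$.
\end{lem}

\begin{proof}
If $\Lambda=0$, take $u^*:=u$. Otherwise we apply the construction below to $u/\Lambda$ and multiply the result by $\Lambda$. We may thus assume that $|\nabla u|\le1$ and $|\det\nabla u|\le K^{-\beta}$. Let $S:=\frac13Q$, which is a union of children.

\smallskip\noindent{\bf Step 1: Separation.}
We construct $u_1$ with $u_1=u$ on $\partial Q$ and
\begin{equation}\label{u1}
|\nabla u_1|\le C,\qquad|\det\nabla u_1|\le CK^{-\beta},\qquad\det\nabla u_1=0\ \text{ outside }S,
\end{equation}
such that in addition
\begin{equation}\label{rows}
\Big|\int\det\nabla u_1(x_1,x_2)\,dx_1\Big|\le C|m|\quad\text{for a.e. }x_2,\quad\text{if }n=2 .
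\end{equation}
For $n\ge3$, take $u_1:=u\circ\pi_3$.

For $n=2$, let $B\subset S$ be the ball of radius $\frac1{20}$ about $(\frac1{10},0)$, let $I:=[-\frac1{200},\frac1{200}]$, and put $u_0:=u\circ\pi_{100}\circ\kappa_B$. This map satisfies \eqref{u1}, its Jacobian vanishes outside $I^2$, and it is constant on $\frac12B$. Define a Lipschitz function $W$ supported in $I$ by
\[
W'(x_2)=100\,m\,\chi_I(x_2)-\int\det\nabla u_0(x_1,x_2)\,dx_1 .
\]
This is possible because the right-hand side has integral zero. We have $|W|+|W'|\le CK^{-\beta}$. Choose $\xi\in C_c^\infty(-\frac1{100},\frac1{100})$ with $\xi=1$ on $I$, and a smooth $\zeta$ supported in $I$ with $\int\zeta=1$. With $y:=x_1-\frac1{10}$, let
\[
w(x):=\big(y\,\xi(y)\xi(x_2),\ \zeta(y)W(x_2)\big).
\]
Then $w$ is supported in $\frac12B$ and $\det\nabla w=\zeta(y)W'(x_2)$. Hence $u_1:=u_0+w$ satisfies \eqref{u1}, and the integral in \eqref{rows} equals $100\,m\,\chi_I(x_2)$.

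\smallskip\noindent{\bf Step 2: The flux to be transported.}
Let $J_0$ be the function which on each child equals the mean of $\det\nabla u_1$ over that child. On $S$, let $J_i$ be the mean of $J_0$ with respect to $x_1,\dots,x_i\in[-\frac16,\frac16]$, and let $J_i:=0$ outside $S$. Put $n':=n$ if $n\ge3$ and $n':=1$ if $n=2$. Since $\int_SJ_0\,dx=m$, and by \eqref{rows} if $n=2$, we have
\begin{equation}\label{Jn}
|J_{n'}|\le C|m| .
\end{equation}
A \emph{row of direction $i$} is a union of $K$ children that are translates of each other in the direction $e_i$. We only use rows with $i\le n'$. On such a row $Z$, the function $J_i-J_{i-1}$ depends only on $x_i$ and has integral zero. It therefore has a primitive $V_Z(x_i)$ supported in $[-\frac16,\frac16]$, and $|V_Z|+|V_Z'|\le CK^{-\beta}$.

\smallskip\noindent{\bf Step 3: Tubes.}
Fix pairwise disjoint open intervals $I_1,\dots,I_n\subset(0,1)$. Choose $\xi_i,\zeta_i\in C_c^\infty(I_i^{n-1})$ with $\int\zeta_i=1$ and $\xi_i=1$ near $\supp\zeta_i$. Choose also $\vartheta\in C_c^\infty(-\frac12,\frac12)$ with $\vartheta=1$ on $[-\frac16,\frac16]$. On a row $Z$ of direction $i$, let $y_k=Kx_k+{\rm const}$, $k\ne i$, be transversal coordinates ranging over $[0,1]$. Define $w_Z$ on $Z$ by
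\[
w_Z^k:=K^{\beta-1}\vartheta(x_i)\,\xi_i(y)\,y_k\quad(k\ne i),\qquad
w_Z^i:=K^{-\beta(n-1)}V_Z(x_i)\,\zeta_i(y),
\]
and extend it by zero. Its support lies in the interior of $Z$. These supports are pairwise disjoint. Indeed, two different directions $i,i'$ only occur if $n\ge3$, and then a coordinate $y_k$ with $k\notin\{i,i'\}$ cannot lie in both $I_i$ and $I_{i'}$.

Since $\beta n=1-\beta$, we have
\begin{equation}\label{w}
|w_Z|+|\partial_iw_Z|\le CK^{\beta-1},\qquad|\nabla w_Z|\le CK^\beta .
\end{equation}
Almost everywhere on $\{\nabla w_Z^i\ne0\}$ we have $\nabla w_Z^k=K^\beta e_k$ for all $k\ne i$. Thus $\det\nabla w_Z=V_Z'(x_i)\zeta_i(y)$, and
\begin{equation}\label{wmass}
\int_P\det\nabla w_Z\,dx=\int_P(J_i-J_{i-1})\,dx\qquad\text{for every child }P\subset Z .
\end{equation}
Let $u_2:=u_1+\sum_Zw_Z$. On $\supp w_Z$, the $i$-th column of $\nabla u_2$ is bounded by $C$ and the other columns by $CK^\beta$. Consequently $|\det\nabla u_2|\le CK^{\beta(n-1)}$ on $Q$, and
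\begin{equation}\label{u2}
\cN(u_2,Q)\le CK^\beta .
\end{equation}

\smallskip\noindent{\bf Step 4: The interaction of $u_1$ with the tubes.}
By \eqref{piola},
\begin{gather*}
\phi_Z:=\det\nabla(u_1+w_Z)-\det\nabla u_1-\det\nabla w_Z=\dv H_Z,\\
H_Z:=\int_0^1\big(\cof(\nabla u_1+t\nabla w_Z)-\cof(t\nabla w_Z)\big)^Tw_Z\,dt .
\end{gather*}
The field $H_Z$ is supported in the interior of $Z$. By \eqref{u1} and \eqref{w}, it satisfies $|H_Z|\le CK^{\beta(n-2)}K^{\beta-1}$. The cross section of $Z$ has measure $K^{1-n}$. Testing with monotone functions of $x_i$ which approximate a step function, we get
\begin{equation}\label{flux}
\Big|\int_{\{x_i<c\}}\phi_Z\,dx\Big|\le CK^{\beta(n-1)-n}\qquad\text{for every }c,
\end{equation}
and the integral vanishes for $c=\pm\frac12$.

For an inner face $F=Z\cap\{x_i=c\}$, where $Z$ has direction $i\le n'$, put $t_F:=-\int_{\{x_i<c\}}\phi_Z\,dx$. For the remaining inner faces put $t_F:=0$. Let $u^*$ be the result of Lemma~\ref{lem:transfer} applied to $u_2$ and the children of $Q$. On a child $P$, the sum in \eqref{tr1} equals $-\sum_Z\int_P\phi_Z\,dx$. By the disjointness of the supports and \eqref{wmass},
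\[
\int_P\det\nabla u^*\,dx=\int_P\Big(\det\nabla u_1+\sum_Z\det\nabla w_Z\Big)dx=\int_PJ_{n'}\,dx .
\]
Together with \eqref{Jn}, this is the first assertion. By \eqref{tr2}, \eqref{u2} and \eqref{flux},
\[
\cN(u^*,P)\le CK^\beta+C\big(K^\beta K^nK^{\beta(n-1)-n}\big)^{1/n}\le CK^\beta .
\]

Finally, $W$, $V_Z$ and $t_F$ are given by integrals of Jacobians against fixed bounded functions. Hence the construction is continuous where $\Lambda>0$. It is continuous at $\Lambda=0$ because $u^*=u$ on $\partial Q$ and $|\nabla u^*|\le C_K\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
After rescaling, $Q=[-\frac12,\frac12]^n$. Take $u^*$ from Lemma~\ref{lem:tube} if $\gamma=\beta$, and from Lemma~\ref{lem:cone} otherwise. The defects $m_P-\int_P\det\nabla u^*\,dx$ add up to zero, since $u^*=u$ on $\partial Q$. They are bounded by $C_K\mu$, since $|m|\le K^n\mu$.

Fix a spanning tree in the graph whose vertices are the children and whose edges are the inner faces. There are unique numbers $t_F$, vanishing off the tree, for which the sums in \eqref{tr1} equal the defects. They are linear in the defects and bounded by $C_K\mu$. Lemma~\ref{lem:transfer} now yields $\hat u$, with $a_P=CK^\beta$ or $a_P=C_0a_P^*$, respectively.
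\end{proof}

\section{Necessary conditions}\label{sec:nec}

The two results of this section are essentially known. We include short proofs which cover all of our exponents.

\begin{prop}[cf.~\cite{SY,BN}]\label{prop:into}
Assume \eqref{H}. If $u\in\dot W^{s,q}(\R^n;\R^n)$, then $\Det\nabla u\in\dot W^{\tau-1,r}$ and $\|\Det\nabla u\|_{\tau-1,r}\le C[u]_{s,q}^n$.
\end{prop}

\begin{proof}
We let $t\to\infty$ in \eqref{Det} and note that $\|\det\nabla u_t\|_r\le Ct^{\tau-1}[u]^n_{s,q}\to0$. If $\tau=0$, then $G:=-\int_0^\infty Y_t\,dt$ converges in $L^1$ by \eqref{omega} and \eqref{Y}, and it has the required properties.

If $\tau>0$, we subtract from $Y_t$ its mean over $B_1$ for $t>1$. The integral then converges in $L^1_{\rm loc}$ by Poincar\'e's inequality. Again $\dv G=\Det\nabla u$, and
\[
|h|^{-\tau}\|\Delta_hG\|_r\le C\int_0^\infty\min\Big\{\Big(\frac t{|h|}\Big)^\tau,\Big(\frac{|h|}t\Big)^{1-\tau}\Big\}\,\omega_u(t)^n\,\frac{dt}t .
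\]
Young's inequality for the measure $dt/t$ and \eqref{omega} give $[G]_{\tau,r}\le C[u]_{s,q}^n$.
\end{proof}

\begin{prop}[cf.~\cite{GO}, and \cite{CDS} for the method]\label{prop:chain}
In Theorem~\ref{thm:dir}, {\rm(iii)} implies {\rm(i)}.
\end{prop}

\begin{proof}
Suppose that \eqref{F} fails, so that in particular $\tau>0$. Let $u,f,\Psi$ have the regularity stated in (iii). Define $\bar\omega$ like $\omega_u$, but with the exponents $(\frac n{n+1},n+1)$ in place of $(s,q)$.

We claim that $\bar\omega(t)\to0$ as $t\to0$. If $q\ge n+1$, the compact support of $u$ gives $\bar\omega(t)\le Ct^{s-n/(n+1)}\omega_u(t)$ for $t\le1$. The claim then follows from \eqref{omega}, because $(s,q)\ne(\frac n{n+1},\infty)$. If $q<n+1$, it follows from \eqref{omega} and the Sobolev embedding $W^{s,q}\subset W^{\frac n{n+1},n+1}$, which holds since $sq\ge n$.

Let $\psi:=\det\nabla\Psi$ and $\varphi\in C_c^\infty(\R^n)$. We test \eqref{Det} with $\varphi\,\psi(u_t)$, whose gradient is $O(t^{-\beta})$ in $L^{n+1}$. By \eqref{Y} for the new exponents, $\|Y_\sigma\|_{(n+1)/n}\le C\sigma^{\beta-1}\bar\omega(\sigma)^n$. Thus
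\[
\Big|\int\varphi\,\psi(u_t)\,(f-\det\nabla u_t)\,dx\Big|\le C\sup_{\sigma\le t}\bar\omega(\sigma)^n\to0 .
\]
We have $\psi(u_t)f\to\psi(u)f$ in $L^1$. On the other hand, $\psi(u_t)\det\nabla u_t=\det\nabla(\Psi\circ u_t)$ tends to $\Det\nabla(\Psi\circ u)$ by Lemma~\ref{lem:cont}. So the chain rule holds, and (iii) is false.
\end{proof}

\section{Sufficient conditions}\label{sec:suff}

Assume \eqref{H} and \eqref{F}. The latter says that $\gamma<1-s$. By \eqref{A}, we can fix $K$ so large that
\begin{equation}\label{K}
C_0A\le\tfrac12K^{1-s}.
\end{equation}
From now on, constants may depend on $n,s,q$. Let $\cD_j$ be the grid of cubes $\rho_j(z+[0,1]^n)$, $z\in\Z^n$. We also fix a $1$-Lipschitz function $\delta:\R^n\to[0,\infty)$, which limits the scales at which a map may be changed near a given point. The constants in Steps~1 and~2 do not depend on $\delta$.

\subsection*{Step 1: Resolving the data into scales}
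Consider sequences $\bG=(G_j)_{j\in\Z}$ of locally Lipschitz vector fields with
\begin{equation}\label{supp}
\supp G_j\subset\{\delta\ge2n\rho_j\}.
\end{equation}
Let $D_j=D_j(\bG)$ be the function which on each $Q\in\cD_j$ has the constant value
\[
\|\nabla G_j\|_{L^\infty(Q)}+\rho_j^{-1}\|G_{j+1}-G_j\|_{L^\infty(Q)} .
\]
Let $X_\delta$ be the space of those sequences for which
\[
\|\bG\|:=\big\|(\rho_j^{1-\tau}\|D_j\|_r)_j\big\|_{\ell^r}<\infty .
\]
On a bounded set, \eqref{supp} forces $G_j=0$ for all sufficiently negative $j$. Hence this norm controls each $G_j$ in $W^{1,\infty}_{\rm loc}$, and $X_\delta$ is a Banach space. Since $\|G_{j+1}-G_j\|_r\le\rho_j\|D_j\|_r$, the limit $G_\infty:=\lim_{j\to\infty}G_j$ exists in $L^1_{\rm loc}$. Moreover,
\begin{equation}\label{Ginf}
[G_\infty]_{\tau,r}\le C\|\bG\| .
\end{equation}
This follows from Lemma~\ref{lem:sum} if $\tau>0$, and from the triangle inequality if $\tau=0$.

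\begin{lem}\label{lem:data}
Let $G\in\dot W^{\tau,r}$ vanish a.e.\ on $\{\delta=0\}$, and let $\delta^{-\tau}G\in L^r(\{\delta>0\})$. Then $G=G_\infty$ for some $\bG\in X_\delta$ with
\[
\|\bG\|\le C\big([G]_{\tau,r}+\|\delta^{-\tau}G\|_r\big).
\]
\end{lem}

\begin{proof}
Let $\tau>0$. Put $\theta_j:=\min\{1,(\rho_j^{-1}\delta-2n)^+\}$, and let $G_j$ be $\theta_j$ times the mollification of $G$ at scale $\rho_j$. Then \eqref{supp} holds and $G_j\to G$ in $L^1_{\rm loc}$.

Let $x\in Q\in\cD_j$. The ball $B:=B_{2n\rho_j}(x)$ contains the $\rho_j$-neighborhood of $Q$. If $\delta\ge(2n+1)\rho_j$ on $Q$, then $\theta_j=\theta_{j+1}=1$ on $Q$, and
\[
\rho_jD_j(x)\le C\rho_j^{-n}\int_B|G(y)-G(x)|\,dy .
\]
Otherwise $\delta\le C\rho_j$ on $B$, and $\rho_jD_j(x)\le C\rho_j^{-n}\int_B|G|\,dy$. Therefore
\[
\rho_j^{1-\tau}\|D_j\|_r\le C\rho_j^{-\tau-n}\int_{|h|<2n\rho_j}\|\Delta_hG\|_r\,dh+C\rho_j^{-\tau}\|G\|_{L^r(\{\delta\le C\rho_j\})}.
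\]
By H\"older's inequality and summation of geometric series, the $\ell^r$ norms of the two terms are at most $C[G]_{\tau,r}$ and $C\|\delta^{-\tau}G\|_r$.

Now let $\tau=0$ and $G\ne0$. Choose $\Gamma_k\in C_c^\infty(\{\delta>0\};\R^n)$ with $\Gamma_0=0$, $\Gamma_k\to G$ in $L^1$ and $\sum_k\|\Gamma_k-\Gamma_{k-1}\|_1\le2\|G\|_1$. Given $j_1<j_2<\dots$, put $G_j:=0$ for $j<j_1$ and $G_j:=\Gamma_k$ for $j_k\le j<j_{k+1}$. For $j_k\ge1$,
\[
\|\bG\|\le\sum_{k\ge1}\big(\|\Gamma_k-\Gamma_{k-1}\|_1+C(\Gamma_k,\Gamma_{k-1})\,\rho_{j_k}\big).
\]
If the $j_k$ are large enough, then \eqref{supp} holds and $\|\bG\|\le3\|G\|_1$.
\end{proof}

\subsection*{Step 2: The iteration}

\begin{prop}\label{prop:main}
Let $\bG\in X_\delta$, and let $g:\R^n\to\R^n$ be Lipschitz with $|\nabla g|\le L$. Suppose that
\[
\Theta:=\|\bG\|^{1/n}+\|L\delta^{1-s}\|_q<\infty .
\]
Then there is a map $u$ with $u=g$ on $\{\delta=0\}$ such that
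\[
\Det\nabla u=\det\nabla g+\dv G_\infty,\qquad[u-g]_{s,q}\le C\Theta .
\]
If $\delta$ is bounded, then $\|u-g\|_q\le C\|\delta\|_\infty^s\Theta$. If $q<\infty$, then $\bG\mapsto u-g$ is continuous from $X_\delta$ to $\dot W^{s,q}$.
\end{prop}

\begin{proof}
{\bf Active cubes.} Call $Q\in\cD_j$ \emph{active} if $\delta\ge\rho_j$ on $Q$, and let $\Omega_j$ be the union of the active cubes of $\cD_j$. Children of active cubes are active. A bounded set meets no active cube of $\cD_j$ if $j$ is sufficiently negative. By \eqref{supp}, $G_j$ vanishes on the inactive cubes of $\cD_j$ and on those of $\cD_{j+1}$. We put
\[
f_j:=\det\nabla g+\dv G_j,\qquad E_j:=\chi_{\Omega_{j+1}}\big(L+D_j^{1/n}\big).
\]
Then $|f_j|\le CE_j^n$ on $\Omega_j$. Since $n(1-s)=1-\tau$ and $\Omega_{j+1}\subset\{\delta\ge\rho_{j+1}\}$,
\begin{equation}\label{E}
\big\|(\rho_j^{1-s}\|E_j\|_q)_j\big\|_{\ell^q}\le C\Theta .
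\end{equation}

{\bf Construction.} We define locally Lipschitz maps $u_j$, and functions $\Lambda_j$ which are constant on the cubes of $\cD_j$, such that for $Q\in\cD_j$:
\begin{enumerate}
\item[(a)] if $Q$ is inactive, then $u_j=g$ and $\Lambda_j=0$ on $Q$;
\item[(b)] if $Q$ is active, then $\int_Q\det\nabla u_j\,dx=\int_Qf_j\,dx$ and $\cN(u_j,Q)\le\Lambda_j|_Q$.
\end{enumerate}
The step from $j$ to $j+1$ on a cube $Q\in\cD_j$ will use only the data and the restrictions of $u_j$ and $\Lambda_j$ to $Q$. Every cube has an inactive ancestor, so (a) starts the recursion and defines $u_j,\Lambda_j$ for all $j\in\Z$.

On each active $Q\in\cD_j$, apply Proposition~\ref{prop:refine} to $u_j$ with $\Lambda:=\Lambda_j|_Q$ and $m_P:=\int_Pf_j\,dx$. On the inactive cubes keep $g$. The resulting map $\hat u$ is continuous, and $\int_P\det\nabla\hat u\,dx=\int_Pf_j\,dx$ for all $P\in\cD_{j+1}$. If $P$ is active, then $\cN(\hat u,P)\le a_P\Lambda_j+CE_j$, whether or not its parent is active.

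Next, apply Lemma~\ref{lem:transfer} to $\hat u$ and the active cubes of $\cD_{j+1}$, with
\[
t_F:=\int_F(G_{j+1}-G_j)\cdot e_i\,d\mathcal H^{n-1}\qquad\text{for $F$ orthogonal to $e_i$},
\]
and call the result $u_{j+1}$. The field $G_{j+1}-G_j$ vanishes on all faces that are not inner. So \eqref{tr1} and the divergence theorem give $\int_P\det\nabla u_{j+1}\,dx=\int_Pf_{j+1}\,dx$. For $F\subset\partial P$ we have $|t_F|\le K\rho_{j+1}^nD_j|_P$. By \eqref{tr2}, properties (a) and (b) therefore hold at level $j+1$ with
\begin{equation}\label{rec}
\Lambda_{j+1}:=C_0a_P\Lambda_j+C_1E_j\qquad\text{on }P\in\cD_{j+1},
\end{equation}
for a suitable $C_1=C_1(n,s,q)$.

{\bf Estimates.} If a function is constant on the cubes of $\cD_j$, then multiplying it by $a_P$ on each child $P$ multiplies its $L^q$ norm by $A$. Unfolding \eqref{rec} and using \eqref{K}, we obtain
\[
\rho_j^{1-s}\|\Lambda_j\|_q\le C\sum_{i<j}2^{i-j}\rho_i^{1-s}\|E_i\|_q .
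\]
By \eqref{E}, the functions $M_j:=\Lambda_j+E_j$ satisfy
\begin{equation}\label{M}
\big\|(\rho_j^{1-s}\|M_j\|_q)_j\big\|_{\ell^q}\le C\Theta .
\end{equation}
The increment $v_j:=u_{j+1}-u_j$ vanishes outside $\Omega_{j+1}$. This set is the union of the active cubes of $\cD_j$ and of the active children of inactive ones. On each of these cubes, $M_j$ is constant, $|\nabla v_j|\le CM_j$, and $v_j$ vanishes at the vertices. Hence
\begin{equation}\label{v}
\rho_j^{-1}|v_j|+|\nabla v_j|\le CM_j\qquad\text{a.e.\ in }\R^n .
\end{equation}
It follows that $u_j\to u:=g+\sum_jv_j$ in $L^q_{\rm loc}$ as $j\to\infty$, and $u=g$ on $\{\delta=0\}$. By Lemma~\ref{lem:sum}, the seminorms $[u_j-g]_{s,q}$ and $[u-g]_{s,q}$ are at most $C\Theta$, and $[u_j-u]_{s,q}\to0$ if $q<\infty$. If $\delta$ is bounded, then $v_j=0$ unless $\rho_{j+1}\le\|\delta\|_\infty$. Summing the bounds $\|v_j\|_q\le C\rho_j^s\Theta$ gives the estimate for $\|u-g\|_q$.

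{\bf The equation.} Let $\varphi\in C_c^\infty(\R^n)$. The function $\det\nabla u_j-f_j$ has mean zero on every cube of $\cD_j$ and is bounded by $CM_j^n$. Therefore
\[
\Big|\int(\det\nabla u_j-f_j)\,\varphi\,dx\Big|\le C(\varphi)\,\rho_j\|M_j\|_q^n
=C(\varphi)\,\rho_j^\tau\big(\rho_j^{1-s}\|M_j\|_q\big)^n .
\]
This tends to zero by \eqref{M}, because $\tau>0$ or $q<\infty$. Clearly $f_j\to\det\nabla g+\dv G_\infty$. Finally, $\det\nabla u_j\to\Det\nabla u$ by Lemma~\ref{lem:cont}, which applies after cutting off the summand $g$ far from $\supp\varphi$. This proves the equation.

{\bf Continuity.} Let $q<\infty$ and $\bG^k\to\bG$ in $X_\delta$, and mark the associated objects by a superscript $k$. We have
\[
|D_j(\bG^k)^{1/n}-D_j(\bG)^{1/n}|\le D_j(\bG^k-\bG)^{1/n},
\]
and \eqref{rec} is linear. As in the proof of \eqref{M}, we get
\begin{equation}\label{Mk}
\sum_j\rho_j^{(1-s)q}\|M_j^k-M_j\|_q^q\to0 .
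\end{equation}
On each cube, $u_j^k$ arises from finitely many continuous constructions whose parameters converge. Thus $v_j^k\to v_j$ pointwise. By \eqref{v}, \eqref{Mk} and dominated convergence, $v_j^k\to v_j$ in $L^q$, with gradients bounded in $L^q$. Hence $[v_j^k-v_j]_{s,q}\to0$ for each $j$. By Lemma~\ref{lem:sum} and \eqref{Mk}, the tails $\sum_{|j|>J}v_j^k$ tend to zero in $\dot W^{s,q}$ as $J\to\infty$, uniformly in $k$. So $[u^k-u]_{s,q}\to0$.
\end{proof}

\subsection*{Step 3: The choice of $\delta$}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Necessity is Proposition~\ref{prop:into}. For sufficiency, let $f=\dv G$ with $[G]_{\tau,r}\le2\|f\|_{\tau-1,r}$.

{\bf Case 1: $\tau r\ne n$.} Take $\delta(x):=|x|$. By the fractional Hardy inequality, there is $c\in\R^n$ with
\begin{equation}\label{hardy}
\|\delta^{-\tau}(G-c)\|_r\le C[G]_{\tau,r}.
\end{equation}
Let us recall why. For $\tau=0$ take $c=0$. For $\tau>0$, let $c_k$ be the mean and $d_k$ the Gagliardo seminorm of $G$ on $U_k:=\{2^k\le|x|<2^{k+2}\}$. Then $\|(d_k)\|_{\ell^r}\le C[G]_{\tau,r}$, and by Jensen's inequality,
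\[
2^{-k\tau}\|G-c_k\|_{L^r(U_k)}+2^{k(n/r-\tau)}|c_{k+1}-c_k|\le C(d_k+d_{k+1}).
\]
So $c_k$ has a limit $c$, as $k\to\infty$ if $\tau r<n$ and as $k\to-\infty$ if $\tau r>n$. Young's inequality bounds the $\ell^r$ norm of $2^{k(n/r-\tau)}|c_k-c|$, and \eqref{hardy} follows.

By \eqref{Ginf}, \eqref{hardy} and Lemma~\ref{lem:data}, the map $\bG\mapsto\dv G_\infty$ is a bounded linear surjection of $X_\delta$ onto $\dot W^{\tau-1,r}$. By the Bartle--Graves theorem \cite[Proposition 7.2]{Mi}, a bounded linear surjection between Banach spaces has a continuous right inverse $\mathcal S$ with $\|\mathcal Sf\|\le C\|f\|$. Proposition~\ref{prop:main} with $g=0$ and $\bG=\mathcal Sf$ gives all assertions.

{\bf Case 2: $\tau r=n$.} Let $\xi\in C_c^\infty(B_2)$ with $\xi=1$ on $B_1$. For $R\in\mathbb N$ let $G^R:=\xi(\cdot/R)(G-c_R)$, where $c_R$ is the mean of $G$ over $B_{2R}$. By the fractional Poincar\'e inequality,
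\[
[G^R]_{\tau,r}+R^{-\tau}\|G^R\|_r\le C[G]_{\tau,r}.
\]
Lemma~\ref{lem:data} and Proposition~\ref{prop:main} with $\delta\equiv R$ and $g=0$ yield maps $u^R$ with $\Det\nabla u^R=f$ in $B_R$ and $[u^R]_{s,q}^n\le C[G]_{\tau,r}$. After subtracting their means over $B_1$, a subsequence converges in $L^1_{\rm loc}$ by compact embedding. The limit obeys the same bound, and its Jacobian is $f$ by Lemma~\ref{lem:cont}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
{\bf (i) implies (ii).} Let $d:=\dist(\cdot,\R^n\setminus\Omega)$ and $\delta:=\min\{\varepsilon,d\}$, where $0<\varepsilon\le1$. Since $\Omega$ is a bounded Lipschitz domain, $|B_{2d(x)}(x)\setminus\Omega|\ge c(\Omega)\,d(x)^n$ for all $x\in\Omega$. As $G$ vanishes outside $\Omega$, the definition of the seminorm gives $\|d^{-\tau}G\|_r\le C(\Omega)[G]_{\tau,r}$. So Lemma~\ref{lem:data} and Proposition~\ref{prop:main} provide a solution, with $\Theta=O(\varepsilon^{-\tau/n})$. Moreover,
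\[
\|u-g\|_q=O(\varepsilon^{s-\tau/n})=O(\varepsilon^{(n-1)/n}),
\]
which proves the last assertion of the theorem.

{\bf (ii) implies (iii).} Here we do not assume \eqref{F}. Let $c$ be the mean of $x_1$ over $\Omega$. Choose $g\in C_c^\infty(\R^n;\R^n)$ and $\psi\in C_c^\infty(\R)$ such that for $x\in\Omega$,
\[
g(x)=\big(x_1,\dots,x_{n-1},(x_1-c)x_n\big),\qquad\psi(x_1)=x_1-c=\det\nabla g(x).
\]
Let $\Psi(y):=(\int_0^{y_1}\psi,\,y_2,\dots,y_n)$, so that $\det\nabla\Psi(y)=\psi(y_1)$.

Since $\Omega$ is connected, the Hahn--Banach theorem shows that the divergences of fields in $C_c^\infty(\Omega;\R^n)$ are dense among the functions of mean zero in $L^1(\Omega)$. We can thus pick such a field $G$ for which $f:=\det\nabla g+\dv G\in C_c^\infty(\R^n)$ satisfies
\[
\|\psi\|_\infty\int_\Omega|f|\,dx<\int_\Omega(x_1-c)^2\,dx .
\]
Let $u$ be given by (ii). Outside $\Omega$ we have $\psi(u^1)f=\det\nabla(\Psi\circ g)$, and the latter function has integral zero over $\R^n$. Hence
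\[
\int_{\R^n}\psi(u^1)f\,dx=\int_\Omega\psi(u^1)f\,dx-\int_\Omega(x_1-c)^2\,dx<0 .
\]
On the other hand, $\Psi\circ u$ has compact support, so $\langle\Det\nabla(\Psi\circ u),1\rangle=0$ by \eqref{Det}. This proves (iii).

{\bf (iii) implies (i)} by Proposition~\ref{prop:chain}.
\end{proof}

\section{Proof of the corollary}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor}]
{\bf (i)} Conditions \eqref{H} and \eqref{F} hold. We have $\tau-1-\frac nr=-\frac np$ and $p<r<\infty$. For such exponents, Jawerth's embedding \cite{Ja} states that $\mathcal H^p\subset\dot B^{\tau-1}_{r,p}$ continuously, and the latter space embeds into $\dot B^{\tau-1}_{r,r}$. Since $\tau r=n$ only if $p=n$, the assertion follows from Theorem~\ref{thm:range}.

{\bf (ii)} Let $q:=n/s$, so that $[\cdot]_{s,q}$ is invariant under dilations. The space $W^{s,n/s}$ does not embed into $L^\infty$. So there are $\varphi_k\in C_c^\infty(B_1)$ with $\|\varphi_k\|_q+[\varphi_k]_{s,q}\le2^{-k}$ and $\mu_k:=|\{\varphi_k>k\}|>0$. For a ball $B=B_R(z)$ and $R,\lambda\in(0,1]$, put
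\[
G(x):=-\varphi_k\Big(\frac{x-z}R\Big)e_1,\qquad g(x):=x-G(x),\qquad\delta:=\min\{\lambda R,\dist(\cdot,\R^n\setminus B)\}.
\]
Then $\det\nabla g+\dv G=1$ and $|\nabla g|\le L:=C(k)/R$. By scaling,
\[
\|L\delta^{1-s}\|_q\le C(k)\lambda^{1-s},\qquad
[G]_{\tau,r}+\|\delta^{-\tau}G\|_r\le C(k,\lambda)R^{n-1}.
\]
Fix $0<\varepsilon\le2^{-k}$ with $\varepsilon^q<\mu_k$. Choose first $\lambda$ and then $R$ small enough. Lemma~\ref{lem:data} and Proposition~\ref{prop:main} yield a map $u_k$, equal to the identity outside $B$, with
\[
\Det\nabla u_k=1,\qquad[u_k-g]_{s,q}\le\varepsilon,\qquad\|u_k-g\|_q\le\varepsilon R^s .
\]
The set $\{|u_k-g|>1\}$ has measure at most $\varepsilon^qR^n<\mu_kR^n$. Hence $w_k:=u_k-{\rm id}$ satisfies $\|w_k\|_\infty\ge k-1$ and $\|w_k\|_q+[w_k]_{s,q}\le3\cdot2^{-k}$.

Since $R$ may be taken arbitrarily small, we can choose the balls for different $k$ with disjoint closures and converging to the origin. By locality, ${\rm id}+\sum_{k\le m}w_k$ has Jacobian $1$ for every $m$. By Lemma~\ref{lem:cont} and locality, so has $u:={\rm id}+\sum_kw_k$. This map is not essentially bounded near the origin.
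\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} F.~Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} 167 (1991), 153--206.

\bibitem{BCL} H.~Brezis, J.-M.~Coron, E.~H.~Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986), 649--705.

\bibitem{BN} H.~Brezis, H.-M.~Nguyen, The Jacobian determinant revisited, \emph{Invent. Math.} 185 (2011), 17--54.

\bibitem{CLMS} R.~Coifman, P.-L.~Lions, Y.~Meyer, S.~Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} 72 (1993), 247--286.

\bibitem{CDS} S.~Conti, C.~De~Lellis, L.~Sz\'ekelyhidi~Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in: \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{CDK} G.~Cupini, B.~Dacorogna, O.~Kneuss, On the equation $\det\nabla u=f$ with no sign hypothesis, \emph{Calc. Var. Partial Differential Equations} 36 (2009), 251--283.

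\bibitem{DM} B.~Dacorogna, J.~Moser, On a partial differential equation involving the Jacobian determinant, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 1--26.

\bibitem{DS} S.~Daneri, L.~Sz\'ekelyhidi~Jr., Non-uniqueness and $h$-principle for H\"older-continuous weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 471--514.

\bibitem{GO} P.~Gladbach, H.~Olbermann, Coarea formulae and chain rules for the Jacobian determinant in fractional Sobolev spaces, \emph{J. Funct. Anal.} 278 (2020), 108312.

\bibitem{GKL} A.~Guerra, L.~Koch, S.~Lindberg, Nonlinear open mapping principles, with applications to the Jacobian equation and other scale-invariant PDEs, arXiv:2010.10497.

\bibitem{neg} \emph{Hardy space functions that are not Jacobians}, preprint (2026), arXiv:2612.11999.

\bibitem{HLM} S.~Hencl, Z.~Liu, J.~Mal\'y, Distributional Jacobian equal to $\mathcal H^1$ measure, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 947--955.

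\bibitem{Hy} T.~Hyt\"onen, The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator, \emph{J. Math. Pures Appl.} 156 (2021), 351--391.

\bibitem{Iw} T.~Iwaniec, Nonlinear commutators and Jacobians, \emph{J. Fourier Anal. Appl.} 3 (1997), 775--796.

\bibitem{Ja} B.~Jawerth, Some observations on Besov and Lizorkin--Triebel spaces, \emph{Math. Scand.} 40 (1977), 94--104.

\bibitem{KRW} K.~Koumatos, F.~Rindler, E.~Wiedemann, Differential inclusions and Young measures involving prescribed Jacobians, \emph{SIAM J. Math. Anal.} 47 (2015), 1169--1195.

\bibitem{KK} S.~Kr\"omer, M.~Kru\v z\'\i k, Oscillations and concentrations in sequences of gradients up to the boundary, \emph{J. Convex Anal.} 20 (2013), 723--752.

\bibitem{LS} S.~Li, A.~Schikorra, $W^{s,\frac ns}$-maps with positive distributional Jacobians, arXiv:1905.07338.

\bibitem{Li} S.~Lindberg, On the Hardy space theory of compensated compactness quantities, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 709--742.

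\bibitem{Mc} C.~T.~McMullen, Lipschitz maps and nets in Euclidean space, \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\bibitem{Mi} E.~Michael, Continuous selections.~I, \emph{Ann. of Math.} 63 (1956), 361--382.

\bibitem{Mu} S.~M\"uller, On the singular support of the distributional determinant, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993), 657--696.

\bibitem{RY} T.~Rivi\`ere, D.~Ye, Resolutions of the prescribed volume form equation, \emph{NoDEA} 3 (1996), 323--369.

\bibitem{SY} W.~Sickel, A.~Youssfi, The characterisation of the regularity of the Jacobian determinant in the framework of potential spaces, \emph{J. London Math. Soc.} 59 (1999), 287--310.

\bibitem{WY} S.~Wenger, R.~Young, Constructing H\"older maps to Carnot groups, arXiv:1810.02700.

\end{thebibliography}

\end{document}
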